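\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[text={6.5in,9.0in},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Norm}[1]{\left\|#1\right\|}
\newcommand{\mass}[1]{\|#1\|_{L^1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Continuation beyond blow-up for the superlinear\\ stochastic heat equation on $\R^d$}
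\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the stochastic heat equation on $\R^d$ with a diffusion coefficient of order $u^\gamma$, where $\gamma>1$ is arbitrary. Solutions may blow up, and in 1996 Mueller raised the problem of extending them beyond blow-up. We prove that there is a canonical extension. The solutions of the truncated equations converge on the whole time axis to a limit that does not depend on the truncation, and we characterize this limit intrinsically. It solves the equation up to an additional sink, which is a random measure. For white and Riesz noises the sink can be nonzero exactly when $\gamma$ is supercritical, and we compute its Hausdorff dimension. For space-time white noise and $\gamma>3/2$, this dimension is $(2\gamma-3)/(2\gamma-2)$, and the extension is a classical solution on an open set of times of full measure.
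\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about what happens after blow-up to nonnegative solutions of the \textit{stochastic heat equation}
\begin{equation}\label{E:SHE}
\begin{dcases}
\frac{\partial u(t,x)}{\partial t}=\frac12\Delta u(t,x)+\sigma(u(t,x))\dot W(t,x), & t>0,\ x\in\R^d,\\
u(0,\cdot)=u_0,
\end{dcases}
\end{equation}
the model case being $\sigma(u)=u^\gamma$. Here $\dot W$ is a centered Gaussian noise with covariance $\delta(t-s)f(x-y)$, relative to a filtration $(\cF_t)$ satisfying the usual conditions. We write
\[
\Norm{g}_\cH^2=\iint g(x)g(y)f(x-y)\,\ud x\,\ud y .
\]
Let $p_t$ be the heat kernel, $P_tg=p_t*g$ and $u_t=u(t,\cdot)$. The mild form of \eqref{E:SHE}, with the stochastic integral of \cite{Wa86,Da99}, is
\begin{equation}\label{E:Mild}
u(t,x)=P_tu_0(x)+\int_0^t\!\int_{\R^d}p_{t-s}(x-y)\sigma(u(s,y))\,W(\ud s,\ud y).
\end{equation}
For bounded integrable data, one solves \eqref{E:Mild} by replacing $\sigma$ with a Lipschitz function $\sigma_n$ that equals $\sigma$ on $[0,n]$. The solution $u_n$ of this truncated equation is global, but it is used only until it reaches the level $n$. Patching gives the \textit{classical solution}, which lives until its supremum explodes.

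Much work has gone into deciding whether explosion occurs. Chen, Foondun, Huang and Salins \cite{CFHS25}, building on \cite{DKZ19,CH23}, excluded it on $\R^d$ when $\sigma$ exceeds linear growth by certain logarithmic factors, even in the presence of an Osgood drift. They asked how fast $\sigma$ may grow. For space-time white noise and $\sigma(u)=u^\gamma$, there is no explosion if $\gamma<3/2$ \cite{Mu91,Kr96} or, on the circle, if $\gamma=3/2$ \cite{Sa25}. On an interval, explosion has positive probability if $\gamma>3/2$ \cite{MS93,Mu00}. For Riesz noise on bounded domains, Franzova \cite{Fr99} and Salins and Zhang \cite{SZ25} proved non-explosion up to the exponent $\gamma_c$ in \eqref{E:exponents} below, and \cite{SZ25} conjectures that this exponent is critical. See \cite{SZ26} for the interaction with a superlinear drift.

These results say nothing about times after the explosion. Mueller \cite{Mu96} stated the goal of extending solutions beyond blow-up, and as a step towards it he proved local well-posedness for certain unbounded initial data. Noble \cite{No14} states that on the circle the white-noise equation has global solutions in spaces of $L^p$ type for every $\gamma>1$; we return to this in Remark~\ref{R:sink}. For deterministic semilinear heat equations the corresponding question is classical. There the truncated solutions often tend to $+\infty$ everywhere after the blow-up time \cite{BC87,GV97}.

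We show that for \eqref{E:SHE} the truncated solutions always have a finite limit, and that above the critical exponent this limit satisfies an equation with an additional term. We work under the following assumptions.

\begin{assumption}\label{A:noise}
Either $d=1$ and $f=\delta_0$, or $f$ is a nonnegative, locally integrable, nonnegative-definite function. For some $\alpha\in(0,1]$, and with $\beta\coloneqq2-2\alpha$, the spectral measure satisfies
\[
cR^\beta\le \widehat f(\{|\xi|\le R\})\le CR^\beta\qquad\text{for all }R\ge1 .
\]
\end{assumption}

The upper bound is equivalent to the noise assumption of \cite{CFHS25}. The lower bound says that $\alpha$ is the exact exponent.

\begin{assumption}\label{A:sigma}
We have $\sigma(0)=0$ and, for some $\gamma>1$ and $c_\sigma\in(0,1]$,
\[
c_\sigma(v-u)^\gamma\le\sigma(v)-\sigma(u)\le C(1+v^{\gamma-1})(v-u),\qquad 0\le u\le v .
\]
\end{assumption}

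\begin{assumption}\label{A:initial}
The datum $u_0$ belongs to the set $V$ of nonnegative functions in $L^1(\R^d)\cap L^\infty(\R^d)$.
\end{assumption}

Three exponents will appear:
\begin{equation}\label{E:exponents}
\gamma_c=1+\frac\alpha d,\qquad q=1+\frac{2(\gamma-1)}\alpha,\qquad D=d-\frac\alpha{\gamma-1}.
\end{equation}
Note that $D>0$ if and only if $\gamma>\gamma_c$.

\begin{definition}\label{D:solution}
A progressively measurable field $u\ge0$ on $[0,\infty)\times\R^d$ is an \textit{extended solution} of \eqref{E:SHE} if the following hold.
\begin{enumerate}
\item[(i)] Almost surely, $\sup_{t\le T}\mass{u_t}$ and $\int_0^T\Norm{\sigma(u_t)}_\cH^2\ud t$ are finite for all $T$. There is an adapted random measure $\mu\ge0$ on $(0,\infty)\times\R^d$, finite on bounded time intervals, such that for each $\varphi\in C_b^2(\R^d)$, almost surely for all $t$,
\begin{equation}\label{E:Weak}
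\ip{u_t,\varphi}=\ip{u_0,\varphi}+\int_0^t\ip{u_s,\tfrac12\Delta\varphi}\,\ud s+\int_0^t\!\!\int\varphi\,\sigma(u)\,\ud W-\int_{(0,t]\times\R^d}\varphi\,\ud\mu .
\end{equation}
\item[(ii)] Let $S$ be a finite stopping time, and let $g$ be $\cF_S$-measurable and bounded by a constant, with $0\le g\le u_S$. Then the classical solution started from $g$ at time $S$ stays below $u$ until it explodes.
\end{enumerate}
We call $\mu$ the \textit{sink}. Inequalities between fields are meant for all $t$ and almost every $x$.
\end{definition}

Thus $u$ is a subsolution in the sense of distributions and a supersolution in the sense of potential theory. Condition (ii) prevents mass from being discarded at will. Here is our main result.

\begin{theorem}\label{T:Main}
Let Assumptions \ref{A:noise}--\ref{A:initial} hold, with any $\gamma>1$.
\begin{enumerate}
\item There is an extended solution $u$, and it is pathwise unique. It agrees with the classical solution before the explosion time.
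\item Let $\sigma_n$ be any nondecreasing, globally Lipschitz functions with $\sigma_n=\sigma$ on $[0,n]$, and let $u_n$ be the corresponding solutions. Then, for every $T>0$,
\[
\lim_{n\to\infty}\E\int_0^T\!\!\int_{\R^d}\big(|u_n-u|\wedge1\big)\,\ud x\,\ud t=0 .
\]
\item For all $T>0$ and $r\ge1$, with $C$ depending only on $d$, $f$ and $\sigma$,
\begin{equation}\label{E:WeakLq}
\E\int_0^T\!\!\int_{\R^d}(u-r)_+\,\ud x\,\ud t\le C(1+T)\mass{u_0}\,r^{1-q}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The convergence extends to bounded data that do not decay, such as $u_0\equiv1$. Let $u_n^R$ and $u^R$ start from $u_01_{\{|x|\le R\}}$. By (A1) in the Appendix, $\E|u_n-u_n^R|=P_t(u_01_{\{|\cdot|>R\}})$, which tends to zero locally and does not depend on $n$. Hence $\E\int_K(|u_n-\sup_Ru^R|\wedge1)\to0$ for every compact $K\subset[0,\infty)\times\R^d$.
\end{remark}

The next theorem describes the sink. Hausdorff measure and dimension refer to the parabolic metric $|t-s|^{1/2}+|x-y|$, in which space-time has dimension $d+2$.

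\begin{theorem}\label{T:Sink}
Let $\mu$ be the sink of the extended solution.
\begin{enumerate}
\item If $\gamma\le\gamma_c$, then $\mu=0$ almost surely.
\item If $\gamma>\gamma_c$, then almost surely $\mu$ is carried by a set of $\sigma$-finite $D$-dimensional Hausdorff measure.
\item Let $\gamma>\gamma_c$, and suppose that $f=\delta_0$, or that $0<\beta<d$ and $f(x)\le C|x|^{-\beta}$. If $u_0\ne0$, then for every $T>0$,
\[
\E\,\mu\big((0,T]\times\R^d\big)=\mass{u_0}-\E\mass{u_T}>0 .
\]
Almost surely, $\mu$ vanishes on all Borel sets of dimension less than $D$. Hence $\mu$ has Hausdorff dimension exactly $D$ whenever it is nonzero.
\end{enumerate}
\end{theorem}

For the equation studied by Mueller, the solution recovers from its explosions.

\begin{theorem}\label{T:Regular}
Let $d=1$, $f=\delta_0$ and $\gamma>3/2$. Then $\E\int_0^T\Norm{u_t}_{L^\infty}^r\ud t<\infty$ for $2<r<4-3/\gamma$ and all $T$. Almost surely, there is an open set of times of full Lebesgue measure on which $u$ locally coincides with a classical solution.
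\end{theorem}

\begin{example}
For $\sigma(u)=u^\gamma$, all parts of Theorems \ref{T:Main} and \ref{T:Sink} apply to the following noises.
\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|c|c|}
\hline
$f$ & $\gamma_c$ & $q$ & $D$\\ \hline
$\delta_0$, $d=1$ & $\frac32$ & $4\gamma-3$ & $\frac{2\gamma-3}{2\gamma-2}$\\
$|x|^{-\beta}$, $0<\beta<2\wedge d$ & $1+\frac{2-\beta}{2d}$ & $1+\frac{4(\gamma-1)}{2-\beta}$ & $d-\frac{2-\beta}{2\gamma-2}$\\ \hline
\end{tabular}
\end{center}
Theorem~\ref{T:Main} also covers every bounded covariance $f\ge0$ other than zero, with $\alpha=1$.
\end{example}

\begin{remark}\label{R:sink}
No truncated equation has a sink; it appears only in the limit. In the setting of Theorem~\ref{T:Sink}(3), a global weak solution without a sink can therefore neither be the limit of the $u_n$ nor satisfy the comparison property (ii). For $\gamma>3/2$ this applies to any analogue on the line of the solutions in \cite{No14}. Since $\mu$ vanishes before the explosion time, Theorem~\ref{T:Sink}(3) also implies that the classical solution explodes with positive probability. We do not treat drifts or signed solutions.
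\end{remark}

The proofs rest on two ideas. The first is that large noise helps. For suitable concave functions of local averages of $u$, the It\^o correction is negative and dominates the Laplacian. This leads to \eqref{E:WeakLq}, a bound that \textit{improves} as $\gamma$ grows. The second is that mass which reaches a great height does not come back. We follow this mass through many length scales and show that, at each scale, a fixed fraction of it gathers into lumps that essentially never spread out again.

Several ingredients have precedents. The total mass martingale is central in \cite{Mu91,Sa25,SZ25}, and solutions are split into peaks in \cite{MS93,Mu00}. Our labels resemble the tracers of population genetics \cite{DF16}. Continuation by monotone approximation is the method of \cite{BC87,GV97}. The number $D=d-2/(q-1)$ is the critical dimension for removable singularities of $\partial_tu=\Delta u-u^q$ \cite{BF83,BP84}, although we do not use that theory. Theorem~\ref{T:Regular} is modeled on Leray's structure theorem for the Navier--Stokes equations; see \cite{Ag26} for singular times of other SPDEs.

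Section~\ref{S:Prelim} introduces a monotone approximation and proves the a priori estimates. Theorems \ref{T:Main}, \ref{T:Sink} and \ref{T:Regular} are proved in Sections \ref{S:Main}, \ref{S:Sink} and \ref{S:Regular}. The Appendix lists the known facts (A1)--(A4) about Lipschitz equations that we use.

\section{Some preliminaries}\label{S:Prelim}

From now on $T$ is a positive integer, and $\Norm{X}_n=(\E|X|^n)^{1/n}$. To a length $\ell\in(0,1]$ we attach a height and a mass,
\begin{equation}\label{E:scales}
h=\ell^{-\alpha/(\gamma-1)},\qquad m=h\ell^d=\ell^D,\qquad\text{so that}\quad h^{1-q}=\ell^2,\quad h^{2\gamma-2}\ell^{-\beta}=\ell^{-2}.
\end{equation}
On a peak of width $\ell$ and height $h$, noise and diffusion are of the same order.

The letter $B$ denotes a cube of the grid $\ell(j+[0,1)^d)$, $j\in\mathbb Z^d$, with corner $x_B=\ell j$. Fix $\omega\in C_c^\infty(\R^d)$ with $1_{[0,1]^d}\le\omega\le1$ and $\Delta\omega\ge-C\omega$. For instance, take $\omega$ positive in a large ball $\{|x|<R\}$, zero outside, and equal to $\exp(-1/(R-|x|))$ near the boundary. Put $\omega_B=\omega((\cdot-x_B)/\ell)$. Then $\sum_B\omega_B\le C_d$.

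Let $k$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, and let $k_\ell=\ell^{-d}k(\cdot/\ell)$. For $\ell'\le\ell/2$, $s\le2\ell^2$ and all multi-indices $\iota$,
\begin{equation}\label{E:kernel}
\begin{gathered}
|\nabla k_\ell|\le\ell^{-1}k_\ell,\qquad|\partial^\iota k_\ell|\le C_\iota\ell^{-|\iota|}k_\ell,\qquad k_{\ell'}*k_\ell\le Ck_\ell,\\
p_s\le C(\ell^2/s)^{d/2}k_\ell,\qquad P_s\omega_B\le C\ell^dk_\ell(\cdot-x_B).
\end{gathered}
\end{equation}
Since $f\ge0$, the map $g\mapsto\Norm g_\cH^2$ is monotone and superadditive on nonnegative functions. Assumption~\ref{A:noise} gives, for bounded $s$ and for $g\ge0$,
\begin{equation}\label{E:noise}
\Norm{p_s}_\cH^2\le Cs^{\alpha-1},\qquad\int_Bg\le C\ell^{\beta/2}\Norm g_\cH .
\end{equation}
For the second bound, we may assume by monotonicity that $g$ is supported in a ball of radius $\ell$. Then $|\widehat g(\xi)|\ge\cos(1)\int g$ for $|\xi|\le1/\ell$.

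\subsection{The cut process}

Let $g\in V$ with $g\le N$. The \textit{cut process of level $N$} starts from $g$ and evolves as a classical solution, except that whenever its supremum reaches $2N$, the current profile $y$ is replaced by $y\wedge N$. If $\tau_1<\tau_2<\cdots$ are the cut times, its \textit{cut measure} is
\[
\eta=\sum_i\delta_{\tau_i}(\ud t)\,\big(y(\tau_i-,x)-N\big)_+\ud x .
\]

\begin{lemma}\label{L:cut}
Let $y$ be a cut process of level $N$.
\begin{enumerate}
\item Let $y'$ solve \eqref{E:SHE} with a Lipschitz coefficient that equals $\sigma$ on $[0,2N]$, or let $y'$ be a cut process of level $N'\ge2N$. If $y\le y'$ at a stopping time, then $y\le y'$ afterwards.
\item The cut times do not accumulate. The process $y$ satisfies \eqref{E:Weak} with sink $\eta$, and the stochastic integrals there are square integrable martingales.
\end{enumerate}
\end{lemma}

\begin{proof}
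Between cuts both processes solve the same Lipschitz equation, so (A1) applies. A cut of $y$ lowers $y$. A cut of $y'$ preserves the order because $y\le2N\le N'$. This proves (1) up to any accumulation time.

Let $Z$ be the stochastic convolution of $\sigma(y)1_{\{t<\sup_i\tau_i\}}$. By (1), (A1) and (A3), it is continuous with values in $C_0(\R^d)$. Since $y_{\tau_i}\le N$, we have $\|Z_{\tau_{i+1}}-P_{\tau_{i+1}-\tau_i}Z_{\tau_i}\|_{L^\infty}\ge N$. Hence $(\tau_i)$ has no finite limit. Equation \eqref{E:Weak} follows by concatenation. Finally, (1), (A2) and \eqref{E:noise} give $\E\Norm{\sigma(y_s)}_\cH^2\le C\Norm{P_sg}_\cH^2\le C\mass g^2s^{\alpha-1}$ for $s\le T$, with $C=C(N,T)$.
\end{proof}

For $N\ge\Norm{u_0}_{L^\infty}$ a power of two, let $u^N$ be the cut process of level $N$ started from $u_0$, and let $\eta^N$ be its cut measure. By the lemma, $u^N$ increases with $N$, and
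\begin{equation}\label{E:balance}
\E\mass{u^N_t}+\E\,\eta^N((0,t]\times\R^d)=\mass{u_0}.
\end{equation}

The next lemma says that, over a short time, cuts are rare where the data have small local averages.

\begin{lemma}\label{L:bounded}
Let $H\ge1$, $\ell\le1$ and $\kappa\coloneqq\ell^2H^{q-1}\le\kappa_0$. Let $g\in V$ with $g\le H$. Start from $g$ both the solution $\bar y$ with coefficient $\sigma(\cdot\wedge8H)$ and the cut process $y$ of level $2H$, with cut measure $\eta$. Put $Z_t=\bar y_t-P_tg$ and
\[
\pi_B=\Pro\Big(\sup_{[0,2\ell^2]\times B}|Z|>\frac H4\Big),\qquad e_B=\frac{\E\,\eta((0,2\ell^2]\times B)}{H\ell^d}.
\]
Then
\[
\sum_B\big(\pi_B+e_B+\sqrt{e_B}\big)\le C(\kappa_0)\,\kappa\,\ell^{-d}\int(g/H)^{q+1}\ud x .
\]
\end{lemma}

\begin{proof}
Constants may depend on $\kappa_0$ and on the order $n$ of the moments. Put $a_B=k_\ell*g(x_B)/H\le1$. The coefficient is bounded by $CH^\gamma$ and has Lipschitz constant $CH^{\gamma-1}$. Also $H^\gamma\ell^\alpha=H\kappa^{\alpha/2}$. For two points of $[0,2\ell^2]\times B$ at parabolic distance $\lambda\ell$, (A4) gives
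\[
\Norm{Z(t,x)-Z(t',x')}_n\le CH(\kappa\lambda)^{\alpha/2}.
\]
Using this with $t'=0$ and $x'=x$, and also (A2) and \eqref{E:kernel}, we get
\[
\Norm{Z(t,x)}_n\le CH\min\big\{(t/\ell^2)^{\alpha/4},\,(\ell^2/t)^{d/2}a_B\big\}\le CHa_B^\vartheta,\qquad\vartheta=\frac\alpha{2d+\alpha}.
\]
The increments are therefore bounded in $L^n(\Omega)$ by the geometric mean $CH(\kappa\lambda)^{\alpha/4}a_B^{\vartheta/2}$. Kolmogorov's criterion and Chebyshev's inequality, with $n$ large, yield
\[
\pi_B\le C\big(\kappa a_B^{q+1}\big)^4.
\]

Now test the equation of $y$ with $\omega_B$. Since $y\le4H$, the initial term and the drift term are at most $CH\ell^d$. By \eqref{E:noise}, the martingale has quadratic variation at most $C\ell^2H^{2\gamma}\ell^{2d-\beta}\le C(H\ell^d)^2$. Hence $\|\eta((0,2\ell^2]\times B)\|_2\le CH\ell^d$. This random variable vanishes unless $y>2H$ somewhere in the box, and $y\le\bar y\le H+Z$. By the Cauchy--Schwarz inequality, $e_B\le C\sqrt{\pi_B}$. To finish, note that $\sum_Ba_B^{q+1}\le C\ell^{-d}\int(g/H)^{q+1}$ by Jensen's inequality.
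\end{proof}

\subsection{A priori estimates}

For $\Lambda\in[e,\infty]$, call a pair $(w,\Phi)$ of nonnegative functions, with $w$ integrable, \textit{$\Lambda$-coercive} if
\[
\Phi\ge c_\sigma\min(w^\gamma,\Lambda w)\qquad\text{and}\qquad\mass w\le\Lambda^{1/2}.
\]
For $\Lambda=\infty$ this just means $\Phi\ge c_\sigma w^\gamma$. Finite values of $\Lambda$ are needed only for the truncated equations.

\begin{lemma}\label{L:coercive}
For each $C_1$ there is $c_1>0$ with the following property. Let $(w,\Phi)$ be $\Lambda$-coercive, let $0\le\psi\le C_1k_\ell(\cdot-x)$, and put $a=\ip{w,\psi}/h$. If $\Lambda=\infty$, then
\[
h^{-2}\Norm{\Phi\psi}_\cH^2\ge c_1\ell^{-2}a^{2\gamma}.
\]
The same holds if $a$ lies in a compact set $J\subset(0,\infty)$ and $\Lambda\ge\Lambda_0(C_1,\ell,J)$.
\end{lemma}

\begin{proof}
Let $X=\ell^{\beta/2}\Norm{\Phi\psi}_\cH$. By \eqref{E:noise}, $\int_B\Phi\psi\le CX$ for all $B$. By H\"older's inequality, the set $\{w^{\gamma-1}\le\Lambda\}$ contributes to $\ip{w,\psi}$ at most
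\[
\sum_B(CX)^{1/\gamma}\Big(\int_B\psi\Big)^{1-1/\gamma}\le CX^{1/\gamma}.
\]
On its complement $w\le\Phi/(c_\sigma\Lambda)$. We use this bound within distance $\ell\log\Lambda$ of $x$, and the bound $\psi\le C\ell^{-d}/\Lambda$ farther away. Altogether,
\[
ha\le CX^{1/\gamma}+CX\Lambda^{-1}(\log\Lambda)^d+C\ell^{-d}\Lambda^{-1/2}.
\]
In both cases of the lemma this forces $X\ge(ha/2C)^\gamma$. Now use \eqref{E:scales}.
\end{proof}

We fix one value $C_1=C_1(d)$ that is large enough for all applications below. For a large constant $C_2$, define the convex function
\[
G(a)=\int_0^a\exp\big(-C_2r^{2-2\gamma}\big)\,\ud r,\qquad a\ge0 .
\]

\begin{lemma}\label{L:Ito}
Let $v\ge0$ satisfy part (i) of Definition~\ref{D:solution}. Put $a=k_\ell*v/h$ and $F(t)=h\,\E\int G(a(t,x))\,\ud x$. Then
\begin{equation}\label{E:Ito}
F(0)+\ell^{-2}h\,\E\int_0^t\!\!\int aG'(a)\,\ud x\,\ud s\le F(t)+\mass{u_0}-\E\mass{v_t}.
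\end{equation}
In particular, for every $\varepsilon>0$,
\begin{equation}\label{E:smoothed}
\E\int_0^\infty\!\!\int(k_\ell*v)\,1_{\{k_\ell*v\ge\varepsilon h\}}\,\ud x\,\ud s\le C(\varepsilon)\,\ell^2\mass{u_0}.
\end{equation}
\end{lemma}

\begin{proof}
The mass of $v$ is a nonnegative local supermartingale, so $\E\mass{v_t}\le\mass{u_0}$. Fix $x$. The process $a(\cdot,x)$ has drift $\frac12\Delta a$, with $|\Delta a|\le C\ell^{-2}a$, and a nonincreasing part due to the sink. By Lemma~\ref{L:coercive}, its continuous martingale part has quadratic variation at rate at least $c_1\ell^{-2}a^{2\gamma}$.

The function $\chi(a)=a-G(a)$ is nonnegative and nondecreasing, and $a^{2\gamma}G''(a)=(2\gamma-2)C_2\,aG'(a)$. If $C_2$ is large, It\^o's formula gives
\[
\chi(a(t,x))+\ell^{-2}\int_0^taG'(a)\,\ud s\le\chi(a(0,x))+\frac12\int_0^t\Delta a\,\ud s+\text{a local martingale}.
\]
On bounded time intervals the local martingale is bounded below by an integrable variable, so its expectation is at most zero. Take expectations and integrate in $x$. Since $\int\Delta a\,\ud x=0$, we obtain \eqref{E:Ito}. Then \eqref{E:smoothed} follows from $F(t)\le\E\mass{v_t}$ and $G'(\varepsilon)>0$.
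\end{proof}

We now remove the smoothing.

\begin{proposition}\label{P:WeakLq}
Estimate \eqref{E:WeakLq} holds for $u^N$, uniformly in $N$. Consequently, for $H\ge1$ and $1\le q'<q$, with constants that depend also on $T$, $q'$ and $\mass{u_0}$,
\begin{equation}\label{E:moments}
\E\int_0^T\!\!\int(u^N\wedge H)^{q+1}\le CH,\qquad\E\int_0^T\!\!\int(u^N)^{q'}1_{\{u^N>H\}}\le CH^{q'-q}.
\end{equation}
\end{proposition}

\begin{proof}
Let $I(r)=\E\int_0^T\!\int(u^N-r)_+$ and $I^*=\sup_{r\ge1}r^{q-1}I(r)$. We have $I^*<\infty$, because $u^N\le2N$ and $I\le T\mass{u_0}$. From $(u\wedge H)^{q+1}\le q(q+1)\int_0^Hr^{q-1}(u-r)_+\ud r$ we get
\begin{equation}\label{E:layer}
\E\int_0^T\!\!\int(u^N\wedge H)^{q+1}\le C\big(T\mass{u_0}+I^*H\big).
\end{equation}

Fix $\kappa\in(0,1]$. Given $r\ge1$, put $H=2r$ and $\ell^2=\kappa H^{1-q}$. For $t>\ell^2$, let $\E'$ denote expectation given $\cF_{t-\ell^2}$, and let $g_0=u^N_{t-\ell^2}$. Start the processes of Lemma~\ref{L:bounded} at time $t-\ell^2$ from $g=g_0\wedge H$. We claim that
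\begin{equation}\label{E:restart}
\E'\mass{(u^N_t-\bar y_t\wedge8H)_+}\le\mass{(g_0-H)_+}+H\ell^d\sum_Be_B .
\end{equation}
If $N\ge4H$, then $y\le u^N$ and $y\le\bar y\wedge8H$. The left side is then at most $\E'\mass{u^N_t}-\E'\mass{y_t}$, and the claim follows from the mass balance \eqref{E:balance} for the two processes. If $N<4H$, then $u^N\le8H$, and $u^N$ lies below the solution $\bar y^0$ with coefficient $\sigma(\cdot\wedge8H)$ started from $g_0$. The left side is then at most $\E'\mass{\bar y^0_t-\bar y_t}=\mass{(g_0-H)_+}$. This proves \eqref{E:restart}.

Next,
\[
(\bar y_t\wedge8H-r)_+\le(P_{\ell^2}g_0-r/2)_++8H\,1_{\{|Z_t|>H/4\}}.
\]
Since $P_{\ell^2}g_0\le Ck_\ell*g_0$ and $H=\kappa^{1/(q-1)}h$, the first term on the right is controlled by \eqref{E:smoothed}. The second term and the sum in \eqref{E:restart} are controlled by Lemma~\ref{L:bounded} with $\kappa_0=1$. Times $t\le\ell^2$ contribute at most $\ell^2\mass{u_0}$ to $I(r)$. Integrating over $t$, we find
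\[
I(r)\le I(2r)+C(\kappa)\mass{u_0}r^{1-q}+C\kappa H^{-q}\,\E\int_0^T\!\!\int(u^N\wedge H)^{q+1}.
\]
By \eqref{E:layer},
\[
I^*\le(2^{1-q}+C\kappa)I^*+C(\kappa)(1+T)\mass{u_0}.
\]
Choosing $\kappa$ small proves \eqref{E:WeakLq} for $u^N$. The first bound in \eqref{E:moments} is now \eqref{E:layer}, and the second follows by summing over dyadic levels.
\end{proof}

The last estimate of this section says that most of the cut measure sits in boxes that each carry a mass of order at least $m$. For dyadic $\ell$, let $Q$ range over the boxes
\[
Q=(t_Q,t_Q+\ell^2]\times B\subset(0,T]\times\R^d,\qquad t_Q\in\ell^2\mathbb Z .
\]
Put $\bar\eta^N(Q)=\E[\eta^N(Q)\mid\cF_{t_Q}]$ and
\[
\Theta(\varepsilon)=\limsup_{\ell\to0}\,\limsup_{N\to\infty}\sum_Q\E\big[\bar\eta^N(Q)\wedge\varepsilon m\big]\le\mass{u_0}.
\]

\begin{proposition}\label{P:concentration}
We have $\Theta(\varepsilon)\to0$ as $\varepsilon\to0$.
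\end{proposition}

\begin{proof}
Fix $K\ge1$ and put $H=Kh$, so that $\kappa=K^{q-1}$. Assume that $h\ge\Norm{u_0}_{L^\infty}$ and $N\ge4H$. Fix a grid time $t\in(0,T)$ and a time $r\in[t-\ell^2,t]$, and put $t'=t+\ell^2$. At time $r$, start the cut process $y\le u^N$ of Lemma~\ref{L:bounded} from $u^N_r\wedge H$. Write $\E_r$ for expectation given $\cF_r$.

Test the equations of $u^N$ and $y$ with $P_{t'-s}\omega_B$. This function is at least $c$ on $Q=(t,t']\times B$, and at most $Ce^{-|j|}$ on $B+\ell j$. Therefore
\begin{align*}
c\,\E_r\eta^N(Q)&\le\ip{u^N_r,P_{t'-r}\omega_B}-\E_r\ip{y_{t'},\omega_B}\\
&\le\ip{(u^N_r-H)_+,P_{t'-r}\omega_B}+CKm\sum_je^{-|j|}e_{B+\ell j}.
\end{align*}
By Jensen's inequality, $\E[\bar\eta^N(Q)\wedge\varepsilon m]\le\E[(\E_r\eta^N(Q))\wedge\varepsilon m]$. We use $(x_1+x_2)\wedge\varepsilon m\le x_1+\sqrt{\varepsilon mx_2}$, sum over $B$, and apply Lemma~\ref{L:bounded}:
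\[
\sum_{Q:\,t_Q=t}\E\big[\bar\eta^N(Q)\wedge\varepsilon m\big]\le C\,\E\mass{(u^N_r-H)_+}+C(K)\sqrt\varepsilon\,H^{-q}\,\E\int(u^N_r\wedge H)^{q+1}.
\]
For $t=0$ the same bound holds with $r=0$, and it is at most $C(K)\sqrt\varepsilon\mass{u_0}$. For $t>0$, average over $r$ and sum over $t$. Since $\ell^{-2}H^{1-q}=K^{1-q}$, Proposition~\ref{P:WeakLq} gives
\[
\Theta(\varepsilon)\le CK^{1-q}+C(K)\sqrt\varepsilon .
\]
Let $\varepsilon\to0$ and then $K\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{T:Main}}\label{S:Main}

The difference between $u^N$ and an extended or truncated solution is a nonnegative field whose only source is $\eta^N$. Uniqueness and convergence both follow from the next proposition, which says that such a field is negligible.

\begin{proposition}[Cut mass does not return]\label{P:NoReturn}
For every $\delta>0$ there are finite $\Lambda_0$ and $N_0$ such that the following holds for $\Lambda\in[\Lambda_0,\infty]$ and $N\ge N_0$. Let $w,\Phi\ge0$ be progressively measurable fields and $\nu\ge0$ an adapted measure such that
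\begin{equation}\label{E:w}
\partial_tw=\tfrac12\Delta w+\Phi\dot W+\eta^N-\nu,\qquad w_0=0,
\end{equation}
in the sense of Definition~\ref{D:solution}(i), including its finiteness conditions. If $(w_t,\Phi_t)$ is $\Lambda$-coercive for all $t$, then
\[
\E\int_0^T\!\!\int(w\wedge1)\,\ud x\,\ud t\le\delta .
\]
\end{proposition}

\begin{proof}
It suffices to obtain the bound $C\delta$, with $C$ independent of $\delta$. We will use dyadic scales $\ell_1<\dots<\ell_K$, chosen in Step~4, and $\ell_0=\ell_1/2$. In Steps 2 and 3, $\ell$ is one of $\ell_1,\dots,\ell_K$, and $\Lambda$ is so large that Lemma~\ref{L:coercive} applies at this scale on the ranges of $a$ indicated there.

\medskip\noindent\textbf{Step 1: labels.}
Put $\bar w=k_{\ell_0}*w$. By \eqref{E:kernel}, the vector field $\nabla\log\bar w_t$, defined as zero when $w_t=0$, is bounded together with all its spatial derivatives. A \textit{label} is an adapted field $\theta$ that is born at a stopping time with a value in $C_b^\infty(\R^d;[0,1])$ and evolves as follows. Between the cut times of $u^N$ it solves, path by path, the linear equation
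\[
\partial_t\theta=\tfrac12\Delta\theta+\nabla\log\bar w\cdot\nabla\theta .
\]
At a cut time $\tau$, let $\zeta$ be the function removed from $u^N$, and let $\bar\zeta=k_{\ell_0}*\zeta$. Each existing label is multiplied by $\bar w_{\tau-}/(\bar w_{\tau-}+\bar\zeta)$, and a new label is born with the value $\bar\zeta/(\bar w_{\tau-}+\bar\zeta)$.

Labels remain in $C_b^\infty(\R^d;[0,1])$, by the maximum principle, and are Lipschitz in time between cuts. Before the first cut $w=0$, since its mass is a nonnegative supermartingale started from zero. From the first cut on, the labels born at cuts add up to one.

We call $z=\theta\bar w$ a \textit{piece}. Between cuts, $\frac12\theta\Delta\bar w+\bar w\,\partial_t\theta=\frac12\Delta z$. At a cut, $\bar w_\tau\le\bar w_{\tau-}+\bar\zeta$, so old pieces do not increase and the new piece is at most $\bar\zeta$. The product rule and the stochastic Fubini theorem show that, after its birth, a piece satisfies
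\begin{equation}\label{E:piece}
\ud\ip{z,\varphi}=\ip{z,\tfrac12\Delta\varphi}\,\ud t+\int\Phi\cdot\big(k_{\ell_0}*(\theta\varphi)\big)\,W(\ud t,\ud y)-\int\varphi(x)\,\nu_z(\ud t,\ud x)
\end{equation}
with a measure $\nu_z\ge0$. This holds first for compactly supported $\varphi$, and then for $\varphi\in C_b^2$ by dominated convergence. Note also that
\begin{equation}\label{E:dual}
\ip{z,\varphi}=\ip{w,k_{\ell_0}*(\theta\varphi)}.
\end{equation}
Thus the same function $k_{\ell_0}*(\theta\varphi)$ multiplies $w$ in \eqref{E:dual} and $\Phi$ in \eqref{E:piece}, and Lemma~\ref{L:coercive} applies to pieces.

By \eqref{E:piece}, $\mass{z_t}$ and $\ip{z_t,P_{t'-t}\omega_B}$ are nonnegative supermartingales. At a stopping time we may split a piece into two, with labels $\omega_B\theta$ and $(1-\omega_B)\theta$. By linearity, the two add up to the original piece at all later times. Finally, testing \eqref{E:w} with smooth cutoffs shows that $\int_{|x|>R}w_t\to0$ as $R\to\infty$, locally uniformly in $t$, almost surely. The same then holds for $\bar w$.

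\medskip\noindent\textbf{Step 2: lumps do not spread.}
Fix $A\ge1$. A \textit{lump} at scale $\ell$ is a piece which, at its birth time $S$, is supported in the support of some $\omega_B$ and has mass at least $Am$. We claim that, for every $t$,
\begin{equation}\label{E:lump}
\E\Big[1_{\{S\le t\}}\int(z_t\wedge1)\,\ud x\Big]\le CA^{-1/2}\,\E\big[1_{\{S\le t\}}\mass{z_S}\big].
\end{equation}
Choose $A_0\ge1$ with $c_1A_0^{2\gamma-2}\ge1$. Let $\chi$ be a concave nondecreasing $C^2$ function that equals the identity on $[0,A_0]$ and is constant on $[2A_0,\infty)$. Put $a=k_\ell*z/h$, and let $Y(t,x)$ be the rate of quadratic variation of the martingale part of $a(\cdot,x)$. Apply Lemma~\ref{L:coercive} with $\psi=k_{\ell_0}*(\theta k_\ell(x-\cdot))$. When $a\in[A_0,2A_0]$, it gives
\[
Y\ge c_1\ell^{-2}a^{2\gamma}\ge\ell^{-2}a^2\ge|\nabla a|^2 .
\]
Hence, up to the differential of a local martingale,
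\[
\ud\chi(a)\le\Big[\tfrac12\Delta(\chi(a))+\tfrac12\chi''(a)\big(Y-|\nabla a|^2\big)\Big]\ud t\le\tfrac12\Delta(\chi(a))\,\ud t .
\]
Here $|\Delta(\chi(a))|\le C\ell^{-2}a$. As in Lemma~\ref{L:Ito}, it follows that $h\int\chi(a)\,\ud x$ decreases in expectation from time $S$ to time $t$. At time $t$, Jensen's inequality and $h\ge1$ give
\[
\int(z_t\wedge1)\le\int\big((k_\ell*z_t)\wedge1\big)\le h\int\chi(a).
\]
At time $S$, the bound $\chi(a)\le C\sqrt a$ and the condition on the support give
\[
h\int\chi(a)\le C\big(m\mass{z_S}\big)^{1/2}\le CA^{-1/2}\mass{z_S}.
\]
This proves \eqref{E:lump}.

\medskip\noindent\textbf{Step 3: lumps form.}
Fix $\varepsilon\in(0,1/2)$ and $L>0$. To \textit{sift} a piece $z$ at scale $\ell$ from a deterministic time $t_0$ means the following. During $[t_0,t_0+L\ell^2]$, whenever
\[
a_B\coloneqq\ip{z,\omega_B}/m\ge A
\]
for some $B$, split off the lump $\omega_Bz$ and continue with the remainder, which we still call $z$. Ties are resolved in a fixed order. By the end of Step~1, only finitely many cubes ever have $a_B\ge\varepsilon$ during this interval. There are finitely many lumps, because each has mass at least $Am$ and their expected total initial mass is at most $\E\mass{z_{t_0}}$.

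We claim that there is $c_2=c_2(\varepsilon,A)\in(0,1]$ such that
\begin{equation}\label{E:sift}
(1-e^{-L})\,\E\mass{z_{t_0+L\ell^2}}\le(1-c_2)\,\E\mass{z_{t_0}}+c_2\sum_B\E\Big[\Big(\int_Bz_{t_0}\Big)\wedge2\varepsilon m\Big],
\end{equation}
where $z_{t_0}$ is the value before any splitting.

Since $\Delta\omega\ge-C\omega$, the drift of $a_B$ is at least $-C\ell^{-2}a_B$. Lemma~\ref{L:coercive}, with $\psi=\ell^{-d}k_{\ell_0}*(\theta\omega_B)$, shows that its rate of quadratic variation is at least $c_1\ell^{-2}a_B^{2\gamma}$ when $a_B\in[\varepsilon,A]$. Let $\Gamma(a)$ be a positive multiple of $(a-\varepsilon)_+^n$ on $[0,A]$, continued along its tangent beyond $A$ and normalized so that $\Gamma'\le1/C_d$. If $n=n(\varepsilon)\ge3$ is large, then
\begin{equation}\label{E:Gamma}
\tfrac12c_1a^{2\gamma}\Gamma''(a)\ge Ca\Gamma'(a)+\Gamma(a),\qquad0\le a\le A .
\end{equation}
Consider
\[
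\Psi_t=\mass{z_t}-e^{-(t-t_0)/\ell^2}\,m\sum_B\Gamma(a_B(t)).
\]
Because $\Gamma'\le1/C_d$ and $\sum_B\omega_B\le C_d$, this is a nondecreasing functional of $z_t$, and
\[
\Psi_t\ge\big(1-e^{-(t-t_0)/\ell^2}\big)\mass{z_t}\ge0 .
\]
In particular, the sink $\nu_z$ and the removal of lumps can only decrease $\Psi$. Between removals all $a_B$ are at most $A$, so the drift of $\Psi$ is nonpositive by It\^o's formula and \eqref{E:Gamma}. Thus $\Psi$ is a supermartingale. Finally, with $c_2=\Gamma'(2\varepsilon)$, convexity gives
\[
m\Gamma(a_B)\ge c_2\Big(\int_Bz-2\varepsilon m\Big)_+ .
\]
Inserting this in $\Psi_{t_0}$ proves \eqref{E:sift}.

\medskip\noindent\textbf{Step 4: iteration over scales.}
By \eqref{E:kernel}, there are numbers $\rho_j=Ce^{-|j|}$, $j\in\mathbb Z^d$, such that $k_{\ell_0}*P_s\omega_B\le\rho_j$ on $B+\ell j$ whenever $s\le2\ell^2$ and $\ell_0\le\ell/2$. Write $Q+\ell j$ for the spatial translate of a box, and put
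\[
\Xi(\ell,N)=\sum_Q\E\Big[\Big(\sum_j\rho_j\bar\eta^N(Q+\ell j)\Big)\wedge2\varepsilon m\Big].
\]
By subadditivity and the reverse Fatou lemma,
\[
\limsup_{\ell\to0}\limsup_{N\to\infty}\Xi(\ell,N)\le\sum_j\rho_j\Theta(2\varepsilon/\rho_j).
\]
The right side tends to zero with $\varepsilon$, by Proposition~\ref{P:concentration}. We now choose the parameters in this order.
\begin{enumerate}
\item Take $A$ with $A^{-1/2}\le\delta$, and $\varepsilon$ with $\sum_j\rho_j\Theta(2\varepsilon/\rho_j)<\delta$. This fixes $c_2$.
\item Take $L$ with $e^{-L}\le c_2/2$, and $K$ with $\big(\frac{1-c_2}{1-c_2/2}\big)^K\mass{u_0}\le\delta$.
\item Take small dyadic scales with $(L+2)\ell_i^2\le\ell_{i+1}^2$ and $(L+2)\ell_K^2\le\delta$, and then $N_0$, such that $\Xi(\ell_i,N)\le\delta$ for $1\le i\le K$ and $N\ge N_0$.
\item Take $\Lambda_0$ as required by Steps 2 and 3 at these scales.
\end{enumerate}

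We sift in $K$ stages. At stage $i$, consider each grid interval $I=(t,t+\ell_i^2]\subset(0,T]$. Let $z^I$ be the sum of the pieces born at cut times in $I$, minus the lumps split off from them at earlier stages. The grids are nested, and these earlier siftings are complete by time $t_0=t+2\ell_i^2$. Sift $z^I$ at scale $\ell_i$ from time $t_0$.

Let $x_i$ be the sum over $I$ of the expected masses that remain at the end of stage $i$. Let $x_0=\E\eta^N((0,T]\times\R^d)\le\mass{u_0}$. The supermartingale properties in Step~1 give
\[
\sum_I\E\mass{z^I_{t_0}}\le x_{i-1},\qquad\E\Big[\int_Bz^I_{t_0}\,\Big|\,\cF_t\Big]\le\sum_j\rho_j\,\bar\eta^N\big(I\times(B+\ell_ij)\big).
\]
By \eqref{E:sift} and Jensen's inequality,
\[
(1-c_2/2)\,x_i\le(1-c_2)\,x_{i-1}+c_2\delta .
\]
The fixed point of this recursion is $2\delta$, so $x_K\le3\delta$.

At each time $t\le T$, the field $\bar w_t$ is the sum of the lumps born so far and, for each interval $I$ of the coarsest grid, of what remains of the pieces born in $I$. By optional stopping, the expected total initial mass of all lumps is at most $x_0$. The expected mass remaining from $I$ never exceeds $\E\eta^N(I\times\R^d)$. Its last sifting ends $(L+2)\ell_K^2$ time units after $I$ begins, and from then on it is at most the contribution of $I$ to $x_K$. Jensen's inequality, the subadditivity of $x\mapsto x\wedge1$ and \eqref{E:lump} now give
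\[
\E\int_0^T\!\!\int(w\wedge1)\le\E\int_0^T\!\!\int(\bar w\wedge1)\le CTA^{-1/2}x_0+(L+2)\ell_K^2x_0+Tx_K\le C\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Define $u=\sup_Nu^N$. Since $u^N$ is the classical solution until its first cut, $u$ is the classical solution until the explosion. By monotone convergence, \eqref{E:WeakLq} and \eqref{E:moments} hold for $u$, and $\E\int_0^T\mass{u_t-u^N_t}\ud t\to0$.

\medskip\noindent\textbf{Step 1: $u$ satisfies (i).}
Let $M^N(\varphi)$ be the stochastic integral in the equation of $u^N$. The continuous martingale $\mass{u_0}+M^N(1)$ is nonnegative. Stopping it at a level $R$ shows that
\[
\Pro\Big(\int_0^\infty\Norm{\sigma(u^N_t)}_\cH^2\ud t>R^2\Big)\le\frac{2\mass{u_0}}R .
\]
Since $\sigma(u^N)\uparrow\sigma(u)$ and $f\ge0$, we get $\int_0^\infty\Norm{\sigma(u_t)}_\cH^2\ud t<\infty$ almost surely. By dominated convergence, $\int_0^\infty\|\sigma(u_t)-\sigma(u^N_t)\|_\cH^2\ud t\to0$. Thus $M^N(\varphi)\to M(\varphi)\coloneqq\iint\varphi\sigma(u)\,\ud W$ locally uniformly in probability. Along a subsequence, this holds almost surely for all $\varphi$ in a countable set that contains $1$ and a convergence-determining family.

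In particular, $\mass{u_t}\le\mass{u_0}+M_t(1)$ for all $t$. Every term of \eqref{E:Weak} for $u^N$, other than the sink, now converges for all $t$. So the sink term converges too. Smooth cutoffs of $\{|x|>R\}$, which we include in the countable set, show that no mass escapes to infinity. Hence, along the subsequence and almost surely,
\begin{equation}\label{E:etamu}
\eta^N((0,t]\times\cdot)\to\mu_t\quad\text{weakly, for all }t,
\end{equation}
where $\mu_t$ is a nondecreasing adapted family of finite measures. We have $\mu_t(\R^d)=\mass{u_0}+M_t(1)-\mass{u_t}$. As a supremum of right-continuous functions, $\mass{u_t}$ is lower semicontinuous from the right. So $\mu_t$ is right-continuous, and it defines the required measure $\mu$.

\medskip\noindent\textbf{Step 2: $u$ satisfies (ii).}
Let $S$ and $g$ be as in (ii), and let $R>\Norm g_{L^\infty}$ be a constant. Let $y$ and $y^N$ solve the equation with coefficient $\sigma(\cdot\wedge R)$, started at time $S$ from $g$ and from $g\wedge u^N_S$. Until $y$ reaches $R$, we have $y^N\le y\le R$. For $N\ge R$, the argument of Lemma~\ref{L:cut}(1) then gives $y^N\le u^N\le u$ on this time interval. By (A1),
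\[
\E\big[y_{S+t}-y^N_{S+t}\mid\cF_S\big]=P_t(g-g\wedge u^N_S)\to0 .
\]
Hence $y_{S+t}\le u_{S+t}$ for rational $t$ such that $S+t$ lies in the interval. Weak right-continuity extends this to the whole interval. Let $R\to\infty$.

\medskip\noindent\textbf{Step 3: uniqueness.}
Let $v$ be an extended solution. Applying (ii) at time zero and at the successive cut times gives $v\ge u^N$. The pair $w=v-u^N$, $\Phi=\sigma(v)-\sigma(u^N)$ satisfies \eqref{E:w}, with $\nu$ the sink of $v$. It is $\infty$-coercive by Assumption~\ref{A:sigma}. Since $0\le v-u\le w$, Proposition~\ref{P:NoReturn} shows that $v=u$ almost everywhere. By weak right-continuity, $v_t=u_t$ for all $t$.

\medskip\noindent\textbf{Step 4: convergence of the truncations.}
Fix $\delta>0$, a finite $\Lambda\ge\Lambda_0$ with $\Lambda^{1/2}>\mass{u_0}$, and $N\ge N_0$. Take $n$ so large that $\sigma(n)\ge2\sigma(2N)$. Then $u_n\ge u^N$ by Lemma~\ref{L:cut}. Define
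\[
R_n=\inf\{r\ge n:\sigma_n(r)\le2\Lambda r\}\in[n,\infty].
\]
Let $\tau$ be the first time at which the supremum of $u_n$ reaches $R_n$ or its mass reaches $\Lambda^{1/2}$. Put
\[
w=(u_n-u^N)1_{\{t<\tau\}},\qquad\Phi=\big(\sigma_n(u_n)-\sigma(u^N)\big)1_{\{t<\tau\}}.
\]
Then \eqref{E:w} holds, with a measure $\nu$ that removes all mass at time $\tau$ and cancels $\eta^N$ afterwards. Let $t<\tau$. Where $u_n\le n$ we have $\Phi\ge c_\sigma w^\gamma$. Where $n<u_n<R_n$ we have $\Phi\ge\sigma_n(u_n)/2\ge\Lambda w$. So the pair is $\Lambda$-coercive, and $\E\int_0^T\!\int(w\wedge1)\le\delta$.

We claim that
\begin{equation}\label{E:tau}
\limsup_{n\to\infty}\Pro(\tau\le T)\le\mass{u_0}\Lambda^{-1/2}.
\end{equation}
By Doob's inequality, the right side bounds the probability that the mass reaches $\Lambda^{1/2}$. It remains to treat the supremum when $R_n<\infty$. Let $\Phi_n=R_n^{-1}\sigma_n(u_n)1_{\{t<\tau\}}$. Since $\sigma_n$ is nondecreasing, for $1\le r\le n$ and $t<\tau$ we have
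\[
\Phi_n\le C(r)R_n^{-1}(u_n\wedge1)+2\Lambda1_{\{u_n>r\}}.
\]
The mass of $u_n$ is at most $\Lambda^{1/2}$ before $\tau$. Letting $n\to\infty$ and then $r\to\infty$, we see that $\Phi_n(t,\cdot)\to0$ in $L^p(\R^d)$ for each finite $p$, uniformly in $t$ and in the sample point. By (A3), the stochastic convolution $Z_n$ of $\Phi_n$ tends to zero in probability, uniformly on $[0,T]\times\R^d$. Up to time $\tau$ we have $u_n/R_n\le\Norm{u_0}_{L^\infty}/n+|Z_n|$, and \eqref{E:tau} follows.

On $\{\tau>T\}$ we have $|u_n-u|\le w+(u-u^N)$ up to time $T$. Outside a ball of radius $r$ we use $\E|u_n-u|\le2P_tu_0$. Altogether,
\[
\limsup_{n\to\infty}\E\int_0^T\!\!\int(|u_n-u|\wedge1)\le\delta+\E\int_0^T\!\mass{u_t-u^N_t}\ud t+\frac{Cr^d}{\Lambda^{1/2}}+2\int_0^T\!\!\int_{|x|>r}P_tu_0 .
\]
Let $N\to\infty$, $\Lambda\to\infty$, $r\to\infty$ and $\delta\to0$, in this order.
\end{proof}

\section{The loss of mass---the proof of Theorem~\ref{T:Sink}}\label{S:Sink}

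For a box $Q$, let $Q^*=I^*\times B^*$ be the union of $Q$ and its neighbors in space and time. Let $\psi_Q$ be smooth, with $1_Q\le\psi_Q\le1_{Q^*}$ and $|(\partial_t+\frac12\Delta)\psi_Q|\le C\ell^{-2}$. If $t_Q>0$, then \eqref{E:Weak} gives
\begin{equation}\label{E:local}
Y^Q_t\coloneqq\ip{u_t,\psi_Q(t)}+\int_{(0,t]\times\R^d}\psi_Q\,\ud\mu\le C\ell^{-2}\iint_{Q^*}u+M^Q_t,
\end{equation}
where $M^Q_t=\int_0^t\!\int\psi_Q\sigma(u)\,\ud W$. The process $Y^Q$ is continuous and starts from zero, and its final value is at least $\mu(Q)$.

\begin{proof}[Proof of Theorem~\ref{T:Sink}]
\textbf{Step 1: the upper bound on the dimension.}
By \eqref{E:etamu}, $\mu(Q)$ is at most the lower limit, along the subsequence, of the $\eta^N$-measure of the union of $Q$ and its spatial neighbors. Fatou's lemma and Jensen's inequality give
\begin{equation}\label{E:muconc}
\limsup_{\ell\to0}\sum_Q\E\big[\mu(Q)\wedge\varepsilon m\big]\le3^d\Theta(\varepsilon).
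\end{equation}
Let $D>0$. Call $Q$ \textit{heavy} if $\mu(Q)>\varepsilon\ell^D$, and let $E_\varepsilon$ be the set of points of $(0,T]\times\R^d$ that lie in heavy boxes of infinitely many dyadic scales. The maximal heavy boxes below any given scale are disjoint and cover $E_\varepsilon$. So the $D$-dimensional Hausdorff measure of $E_\varepsilon$ is at most $C\mu((0,T]\times\R^d)/\varepsilon$. By Fatou's lemma and \eqref{E:muconc}, the expected $\mu$-measure of the complement of $E_\varepsilon$ in $(0,T]\times\R^d$ is at most $3^d\Theta(\varepsilon)$. Part (2) now follows from Proposition~\ref{P:concentration}.

\medskip\noindent\textbf{Step 2: the case $\gamma\le\gamma_c$.}
It suffices to show that $\max_Q\mu(Q)/m\to0$ almost surely. Indeed, \eqref{E:muconc} then gives $\E\mu((0,T]\times\R^d)\le3^d\Theta(\varepsilon)$ for every $\varepsilon$. If $D<0$, this is clear because $m\to\infty$. If $D=0$, then $m=1$, and we must show that $\mu$ has no atoms.

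Put $V_Q=\int_{I^*}\Norm{\sigma(u_t)1_{B^*}}_\cH^2\ud t$ for $t_Q>0$, and $\bar V=\int_0^\infty\Norm{\sigma(u_t)}_\cH^2\ud t<\infty$. Then $\sum_QV_Q\le C\bar V$ by superadditivity. Also $\max_QV_Q\to0$ as $\ell\to0$, by absolute continuity of the time integral. Lemma~\ref{L:coercive} with $\psi=\ell^{-d}1_{B^*}$, together with H\"older's inequality, gives
\[
\Big(\ell^{-2}\iint_{Q^*}u\Big)^{2\gamma}\le CV_Q .
\]
After stopping so that $\bar V$ is bounded, the Burkholder--Davis--Gundy (BDG) inequality gives
\[
\E\sum_Q(M^Q_\infty)^4\le C\,\E\big[\bar V\max_QV_Q\big]\to0 .
\]
By \eqref{E:local}, $\max_{t_Q>0}\mu(Q)\to0$ in probability. So there are no atoms, and part (1) is proved.

\medskip\noindent\textbf{Step 3: the sink is nonzero.}
From now on, assume the hypotheses of part (3). Then $\alpha<1$. Put $b=\beta/d\in(0,1]$ and $q_0=2\gamma-1+b$. Since $\gamma>\gamma_c$,
\begin{equation}\label{E:q0}
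q-q_0=b\Big(\frac{d(\gamma-1)}\alpha-1\Big)>0,\qquad h^{q_0-q}=m^b .
\end{equation}
We have $\Norm g_\cH\le C\Norm g_{L^{2/(2-b)}}$. This is trivial for white noise, and otherwise it is the Hardy--Littlewood--Sobolev inequality. By H\"older's inequality, for $0\le\psi\le1$ and $H\ge1$,
\begin{equation}\label{E:HLS}
\Norm{\psi\,\sigma(u_t)1_{\{u_t>H\}}}_\cH^2\le C\ip{u_t,\psi}^{1-b}\int\psi\,u_t^{q_0}1_{\{u_t>H\}}\,\ud x .
\end{equation}
Also $\|\sigma(u_t)1_{\{u_t\le1\}}\|_\cH^2\le C\mass{u_t}^{2-b}$.

The mass is a nonnegative supermartingale, so $U=\sup_t\mass{u_t}$ has finite moments of all orders less than one. By \eqref{E:moments} and \eqref{E:q0},
\[
\E\Big(\int_0^T\Norm{\sigma(u_t)}_\cH^2\ud t\Big)^{1/2}\le C\,\E U^{1-b/2}+C\big(\E U^{1-b}\big)^{1/2}\Big(\E\int_0^T\!\!\int u^{q_0}1_{\{u>1\}}\Big)^{1/2}<\infty .
\]
Hence $M(1)$ is a true martingale, and $\E\mu((0,t]\times\R^d)=\mass{u_0}-\E\mass{u_t}$ for all $t$.

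Suppose that this quantity vanishes at some $t_1>0$. Then it vanishes on $[0,t_1]$. Since $aG'(a)\ge G(a)$, estimate \eqref{E:Ito} gives $F(t)\ge F(0)+\ell^{-2}\int_0^tF(s)\,\ud s$ on this interval. Therefore
\[
F(0)\exp(t_1\ell^{-2})\le F(t_1)\le\mass{u_0}\qquad\text{for all }\ell\in(0,1].
\]
If $u_0\ne0$, then for all small $\ell$ we have $k_\ell*u_0\ge c$ on a set of measure at least $c$, where $c=c(u_0)>0$. Using $G(a)\ge\frac a2G'(\frac a2)$, we get
\[
F(0)\ge c\exp(-Ch^{2\gamma-2})=c\exp(-C\ell^{-2\alpha}).
\]
Because $\alpha<1$, this is a contradiction as $\ell\to0$.

\medskip\noindent\textbf{Step 4: the lower bound on the dimension.}
Fix a compact subset of $(0,T)\times\R^d$. Let $\ell$ be small, and consider only the boxes that meet this set. There are at most $C\ell^{-d-2}$ of them. Put
\[
J_Q=\iint_{Q^*}u^{q_0}1_{\{u>h\}},\qquad\text{so that}\qquad\sum_Q\E J_Q\le Cm^b
\]
by \eqref{E:moments} and \eqref{E:q0}. Split both terms on the right of \eqref{E:local} according to whether $u\le h$ or $u>h$:
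\[
Y^Q_t\le C_3m+X+M^{\rm low}_t+M^{\rm high}_t,\qquad X=C\ell^{-2}\iint_{Q^*}u1_{\{u>h\}}.
\]
Let $R\ge4C_3m$, and stop both martingales when $Y^Q$ reaches $R$. If $\mu(Q)>R$, one of the last three terms reaches $R/4$. We bound them in turn.
\begin{itemize}
\item By H\"older's inequality and $\ell^{\beta-2}=h^{2\gamma-2}$, we have $X^{1+b}\le C\ell^{\beta-2}\iint_{Q^*}u^{1+b}1_{\{u>h\}}\le CJ_Q$.
\item By \eqref{E:noise}, the quadratic variation of $M^{\rm low}$ is at most $C\ell^2h^{2\gamma}\ell^{2d-\beta}=Cm^2$.
\item By \eqref{E:HLS}, the quadratic variation of the stopped martingale $M^{\rm high}$ is at most $CR^{1-b}J_Q$.
\end{itemize}
Chebyshev's inequality, the exponential martingale inequality and Doob's inequality give
\[
\sum_Q\Pro(\mu(Q)>R)\le Cm^bR^{-1-b}+C\ell^{-d-2}e^{-cR^2/m^2}.
\]
For $\delta\in(0,D)$ and small $\ell$, integrating this bound over $R\ge m\ell^{-\delta}$ yields
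\[
\E\sum_Q\mu(Q)1_{\{\mu(Q)>\ell^{D-\delta}\}}\le C(\delta)\,\ell^{\delta b}.
\]
The right side is summable over dyadic $\ell$. So, almost surely, for $\mu$-almost every point of the compact set, all sufficiently small boxes $Q$ containing it satisfy $\mu(Q)\le\ell^{D-\delta}$. By the mass distribution principle, $\mu$ gives no mass to Borel subsets of the compact set of dimension less than $D-\delta$. Let $\delta\to0$ and exhaust space-time.
\end{proof}

\section{Recovery after blow-up---the proof of Theorem~\ref{T:Regular}}\label{S:Regular}

\begin{proof}[Proof of Theorem~\ref{T:Regular}]
Here $q=4\gamma-3$, so $\gamma r<q$. By \eqref{E:moments} and \eqref{E:balance}, $\E\int_0^T\!\int\sigma(u^N)^r\le C$ uniformly in $N$. Let $Z^N$ be the stochastic convolution of $\sigma(u^N)$. Since cuts only remove mass, $u^N_t\le P_tu_0+Z^N_t$.

Recall that $\int_0^T\Norm{p_t}_{L^2}^2\ud t<\infty$ and $\int_0^T\Norm{p_t(\cdot+z)-p_t}_{L^2}^2\ud t\le C|z|$. The BDG inequality and Young's convolution inequality in $L^{r/2}([0,T]\times\R)$ give
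\[
\E\int_0^T\Norm{Z^N_t}_{L^r}^r\ud t\le C,\qquad\E\int_0^T\Norm{Z^N_t(\cdot+z)-Z^N_t}_{L^r}^r\ud t\le C|z|^{r/2}.
\]
Thus $Z^N$ is bounded in $L^r(\Omega\times[0,T];W^{s,r}(\R))$ for every $s<1/2$. Since $r>2$, we can take $s>1/r$, and then $W^{s,r}\subset L^\infty$. Monotone convergence proves the first assertion.

Fix a time $t$ with $u_t\in V$ almost surely; almost every $t$ has this property. Let $y$ be the classical solution started from $u_t$ at time $t$. Property (ii), applied on the events $\{\Norm{u_t}_{L^\infty}\le R\}$, gives $y\le u$ until $y$ explodes. Lemma~\ref{L:cut}(1) gives $u^N\le y$ until $y$ reaches $2N$. So $u=y$ on an interval $[t,t+\delta_t)$ with $\delta_t>0$.

By Fubini's theorem, almost surely such an interval exists for almost every $t$. The union of the open intervals $(t,t+\delta_t)$ contains all but countably many of these $t$, and so it has full measure.
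\end{proof}

\appendix
\section{Appendix}

We collect the known facts used above. They need only the upper bound in Assumption~\ref{A:noise}. In (A1) and (A2), $y$ is the mild solution of \eqref{E:SHE} with a bounded datum $g\ge0$ and with a coefficient that vanishes at zero and has Lipschitz constant at most $L$, where $L\ge1$. By the strong Markov property of the noise, both facts also apply conditionally after a stopping time.

\begin{enumerate}
\item[(A1)] The solution exists, is unique, and satisfies $\E y_t=P_tg$ \cite{Da99}. If $0\le g\le g'$, then the corresponding solutions satisfy $0\le y\le y'$ \cite{CH19}.
\item[(A2)] For $n\ge2$ and $t\le T$, with $C=C(n,T)$,
\[
\Norm{y(t,x)}_n\le C\exp\big(CL^{2/\alpha}t\big)P_tg(x).
\]
See \cite[Theorem 2.5]{CFHS25} and \cite{CH19}.
\end{enumerate}
In (A3) and (A4), $Z(t,x)=\int_0^t\!\int p_{t-s}(x-y)\Phi(s,y)\,W(\ud s,\ud y)$ is the stochastic convolution of a progressively measurable field $\Phi$.
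\begin{enumerate}
\item[(A3)] If $p>(d+2)/\alpha$, then
\[
\E\sup_{[0,T]\times\R^d}|Z|^p\le C(p,T)\sup_{s\le T}\E\Norm{\Phi_s}_{L^p}^p .
\]
When the right side is finite, $Z$ has continuous paths in $C_0(\R^d)$. This is the factorization estimate; see Step~I in the proof of \cite[Lemma 2.3]{CFHS25}.
\item[(A4)] If $|\Phi|\le M$, $n\ge2$ and $t,t'\le2\ell^2\le2$, then
\[
\Norm{Z(t,x)-Z(t',x')}_n\le C_nM\ell^{\alpha/2}\big(|t-t'|^{1/2}+|x-x'|\big)^{\alpha/2}.
\]
This follows from the BDG inequality, the first bound in \eqref{E:noise}, and the elementary estimates
\begin{align*}
|p_s(x)-p_s(x')|&\le C\big(|x-x'|/\sqrt s\big)^{\alpha/2}\big(p_{2s}(x)+p_{2s}(x')\big),\\
|p_{s'}(x)-p_s(x)|&\le C\big((s'-s)/s\big)^{\alpha/4}\big(p_{2s}(x)+p_{2s'}(x)\big),\qquad s'>s .
\end{align*}
\end{enumerate}

\end{document}
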